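\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\spt}{\operatorname{spt}}
\allowdisplaybreaks
\begin{document}

\title{On stable solutions of the free boundary Allen--Cahn problem in $\R^{4}$ and $\R^{5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that entire stable solutions of the free boundary Allen--Cahn problem in $\R^{n}$, $n\leq5$, are one dimensional. No bound on the energy is assumed. It follows that De Giorgi's conjecture for this problem holds for $n\leq6$, with no assumption on the limits of the solution. These statements were known for $n\leq3$ and $n\leq4$ respectively.
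\end{abstract}

\section{Introduction and main results}

Energies with a double well potential link phase transitions to minimal hypersurfaces. We study the model in which the potential is a step function,
\[
J_{1}(u):=\int\left[|\nabla u|^{2}+\chi_{(-1,1)}(u)\right],\qquad |u|\leq1.
\]
Its critical points solve the \emph{free boundary Allen--Cahn problem}
\begin{equation}
\left\{
\begin{array}{l}
\Delta u=0\text{ in }\Omega:=\{|u|<1\}\subset\R^{n},\\
|\nabla u|=1\text{ on }\Gamma:=\partial\Omega.
\end{array}
\right.\label{EN}
\end{equation}
Solutions will be \emph{classical}: $u:\R^{n}\to[-1,1]$ is continuous, $\Gamma$ is a smooth hypersurface with $\Omega$ locally on one side, and $u$ is smooth in $\overline{\Omega}$. Let $\n$ be the outer normal of $\Omega$ and $H_{\Gamma}:=\partial_{\n}|\nabla u|$. The solution is \emph{stable} if the second variation of $J_{1}$ is nonnegative, that is (see \cite{CJK,CFFS}),
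\begin{equation}
\int_{\Gamma}H_{\Gamma}\varphi^{2}\leq\int_{\Omega}|\nabla\varphi|^{2}\quad\text{for all Lipschitz }\varphi\text{ with compact support in }\overline{\Omega}.\label{stab}
\end{equation}

\medskip

The basic solution is $\mathcal{H}(x_{n})$, where $\mathcal{H}(t)=\max\{-1,\min\{t,1\}\}$. Distinct layers do not interact, so parallel copies with alternating orientations can be stacked at arbitrary distances. All these solutions are stable, and their energy in $B_{R}$ can be of order $R^{n}$. Liu, Wang and Wei \cite{LWW} used a mountain pass argument to construct solutions of (\ref{EN}) in which two layers are joined by a neck. By shrinking the neck they obtained a catenoid type solution of the one phase problem. Whether necks of any kind can occur in a stable solution is the question behind De Giorgi's conjecture for (\ref{EN}), see \cite{CFFS}. It predicts that stable solutions are one dimensional for $n\leq7$, and monotone solutions for $n\leq8$.

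\medskip

Minimizers of $J_{1}$ are one dimensional for $n\leq7$ \cite{Savin,Val}. There are nontrivial minimizers for $n\geq8$ \cite{LWW2} and nontrivial monotone solutions for $n\geq9$ \cite{Kam}. Chan, Fern\'{a}ndez-Real, Figalli and Serra \cite{CFFS} classified stable solutions for $n=3$, and deduced the monotone case for $n=4$. To our knowledge, the conjecture has remained open in all higher dimensions.

The neighbouring problems have advanced further. Stable solutions of the one phase problem are now classified for $n\leq6$ \cite{CFFS,FRS,LZ,OAI1}. For the smooth equation $\Delta u=u^{3}-u$, the stable conjecture was proved for $n=3$ in \cite{CFFFS,L6a}, under an energy bound for $n\leq7$ in \cite{L6b}, and in full in \cite{OAI2}. For that equation stability forces the energy to be $O(R^{n-1})$, see also \cite{LZou}. The stacks above show that this is false for (\ref{EN}).

\medskip

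Our main result is the following.

\begin{theorem}
\label{main}Let $n\leq5$ and let $u$ be a stable classical solution of (\ref{EN}) in $\R^{n}$. Then $u$ is one dimensional. More precisely, either $u$ is constant, or the components of $\Omega$ are parallel slabs of width $2$, on each of which $u$ is affine.
\end{theorem}

\begin{theorem}
\label{mono}Let $n\leq6$ and let $u$ be a classical solution of (\ref{EN}) in $\R^{n}$ with $\partial_{x_{n}}u>0$ in $\Omega$. Then $u$ is one dimensional.
\end{theorem}

\begin{remark}
We do not reach the full conjectured range: Theorem \ref{main} remains open for $n=6,7$, and Theorem \ref{mono} for $n=7,8$. The restriction $n\leq5$ enters mainly in Lemmas \ref{boch} and \ref{bubble}. The only result of 2026 that we use is the curvature estimate (\ref{curv}) for the one phase problem. For Theorem \ref{main} with $n=4$, the version in \cite{FRS} is enough.
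\end{remark}

\medskip

Let us explain where the difficulty lies and how it is overcome. One would like to imitate the proof of the stable Bernstein theorem in $\R^{5}$ by Chodosh, Li, Minter and Stryker \cite{CLMS}. However, the level sets of $u$ resemble minimal hypersurfaces only where they are nearly flat at unit scale. Elsewhere the errors are as large as the main terms, and without an energy bound such regions cannot be treated as a perturbation.

Our first step removes these errors. Stability provides a positive solution $\Psi$ of the linearized problem, and the free boundary is a \emph{minimal} hypersurface for the weight $\Psi$. Hence the weighted area can be minimized inside the layer $\overline{\Omega}$. The minimizer $\Sigma$ is smooth, and although it is not minimal, it satisfies exactly
\[
\frac{3}{4}\int_{\Sigma}|A|^{2}f^{2}\leq\int_{\Sigma}|\nabla f|^{2}.
\]
This device is modelled on the weighted slicing of Schoen and Yau \cite{SY}. In the second step we show that in $\R^{5}$ the $\mu$-bubble method of \cite{CLMS} tolerates both the constant $3/4$ and an arbitrary mean curvature (compare \cite{HLW} for $\delta$-stable minimal hypersurfaces). Combined with the stress tensor of $u$, it gives Euclidean area growth for each component of $\Sigma$. We then prove that each component is flat at large scales.

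There may still be infinitely many components, joined inside $\Omega$ by one phase necks which $\Sigma$ does not see. The last step excludes this by a tilt inequality for $u$, used in a way that does not depend on the number of layers.

\medskip

Section \ref{S2} contains the tilt inequality and some preliminary estimates. We construct $\Sigma$ in Section \ref{S3}, bound its area in Section \ref{S4}, and study it at large scales in Section \ref{S5}. The two theorems are proved in Sections \ref{S6} and \ref{S7}. Constants $c,C>0$ may depend on $u$, but never on the point, the scale or the component of $\Sigma$ considered.

\section{Consequences of the stability inequality\label{S2}}

In this section $2\leq n\leq6$ and $u$ is a stable solution. If $\Gamma$ is empty, then $u$ is constant. Otherwise it suffices to study one component of $\Omega$, because disjoint slabs are parallel. Each component of its boundary separates $\R^{n}$, and on the far side we can redefine $u$ to be the corresponding constant $\pm1$. So from now on \emph{$\Omega$ is connected and $\Gamma\neq\varnothing$}. We call $u$ \emph{flat} if $u=\mathcal{H}(x\cdot e+c)$ with $|e|=1$.

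In $\overline{\Omega}$ we write
\[
p=\nabla u,\qquad S=D^{2}u,\qquad q=1-|p|^{2},\qquad\Phi=\tfrac{1}{2}(1+|p|^{2}).
\]
By \cite[Proposition 2.1]{Wang}, $|p|\leq1$. Hence $H_{\Gamma}\geq0$ and $\frac{1}{2}\leq\Phi\leq1$. Since $|p|=1$ on $\Gamma$, we have $\partial_{\n}p=H_{\Gamma}p$ there. Also $\Delta q=-2|S|^{2}$ and $q=0$ on $\Gamma$. By Hopf's lemma,
\begin{equation}
u\text{ is flat if }H_{\Gamma}=0\text{ at one point, or if }S=0\text{ on an open set.}\label{rigid}
\end{equation}
The stress tensor $T:=(1+|p|^{2})I-2p\otimes p$ satisfies
\begin{equation}
0\leq T\leq2I,\qquad\Div T=0\text{ in }\Omega,\qquad T\n=0\text{ on }\Gamma.\label{T}
\end{equation}

If $\partial_{\n}G=H_{\Gamma}G$ on $\Gamma$ and $w=G_{+}$, integration by parts gives
\begin{equation}
\int_{\Omega}|\nabla(w\varphi)|^{2}-\int_{\Gamma}H_{\Gamma}w^{2}\varphi^{2}=\int_{\Omega}w^{2}|\nabla\varphi|^{2}-\int_{\Omega}w\,\Delta G\,\varphi^{2}.\label{id}
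\end{equation}
Since $\Delta\Phi=|S|^{2}$ and $\partial_{\n}\Phi=H_{\Gamma}\Phi$, the choice $G=\Phi$ and (\ref{stab}) yield
\begin{equation}
\int_{\Omega}|S|^{2}\varphi^{2}\leq2\int_{\Omega}|\nabla\varphi|^{2}.\label{S}
\end{equation}

\subsection{A truncated tilt inequality}

For a unit vector $e$, let $p'=p-(p\cdot e)e$ and
\[
F_{e}:=\Big(|p'|^{2}+\frac{q^{2}}{100}\Big)^{1/2}\leq1.
\]
This function vanishes exactly where $p=\pm e$. The next lemma is a counterpart of Schoen's inequality \cite{SS}, in the truncated form introduced by Bellettini \cite{Bel}. See \cite{FRS,L6b,LZ} for related tangential stability and sheeting estimates.

\begin{lemma}
\label{tilt}Let $F=F_{e}$ or $F=|p|$, let $0<k\leq10^{-3}$, and set $w=(F-k\Phi)_{+}$. Then for all $\varphi$ as in (\ref{stab}),
\[
\int_{\Omega}\left[w|S|^{2}\varphi^{2}+|\nabla(w\varphi)|^{2}\right]\leq C\int_{\Omega}w^{2}|\nabla\varphi|^{2}.
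\]
\end{lemma}

\begin{proof}
We claim that where $F>0$,
\begin{equation}
F\Delta F\geq\frac{|S|^{2}}{300}\text{ in }\Omega,\qquad\partial_{\n}F=H_{\Gamma}F\text{ on }\Gamma.\label{F}
\end{equation}
The boundary condition follows from $\partial_{\n}p=H_{\Gamma}p$ and $q=0$. For $F=|p|$, the inequality is the refined Kato inequality $|p|\Delta|p|\geq|S|^{2}/n$.

Let $F=F_{e}$. At a given point choose coordinates with $e=e_{n}$ and $p'=p_{1}e_{1}$. Put
\[
\Xi=\sum_{j=2}^{n-1}|Se_{j}|^{2},\qquad\zeta=(q+2p_{1}^{2})e_{1}+2p_{1}p_{n}e_{n},\qquad\hat{\zeta}=\zeta/|\zeta|.
\]
Then $|\zeta|^{2}=q^{2}+4p_{1}^{2}$ and $q\nabla p_{1}-p_{1}\nabla q=S\zeta$. Since $F$ is the norm of the vector $(p',q/10)$,
\[
F\Delta F=\Xi+\frac{\lambda}{100}|S\hat{\zeta}|^{2}-\frac{q}{50}|S|^{2},\qquad\lambda:=\frac{q^{2}+4p_{1}^{2}}{q^{2}/100+p_{1}^{2}}.
\]
The quotient $\lambda$ is nonincreasing in $p_{1}^{2}\leq1-q$. Therefore
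\[
\lambda\geq\frac{(2-q)^{2}}{q^{2}/100+1-q}\geq6q+1,
\]
because $(2-q)^{2}-(6q+1)(1-q)=7q^{2}-9q+3\geq\frac{3}{28}>\frac{7}{100}$. Let $\zeta^{\perp}$ be a unit vector orthogonal to $\zeta$ in the plane of $e_{1},e_{n}$. As $S$ is symmetric and trace free, $|S\zeta^{\perp}|^{2}\leq2|S\hat{\zeta}|^{2}+(2n-3)\Xi$. Hence $|S|^{2}\leq3|S\hat{\zeta}|^{2}+10\,\Xi$, and
\[
F\Delta F\geq\Big(\frac{6q+1}{300}-\frac{q}{50}\Big)|S|^{2}=\frac{|S|^{2}}{300}.
\]

By (\ref{F}), $G=F-k\Phi$ satisfies $\partial_{\n}G=H_{\Gamma}G$ and $\Delta G\geq|S|^{2}/500$ where $F>0$. So (\ref{id}) and (\ref{stab}) bound $\int w|S|^{2}\varphi^{2}$. Next, for $f=w\varphi$,
\[
\int_{\Gamma}H_{\Gamma}f^{2}=\int_{\Omega}\Div(f^{2}\nabla\Phi)\leq3\int_{\Omega}|S|^{2}f^{2}+\frac{1}{2}\int_{\Omega}|\nabla f|^{2}.
\]
Inserting this in (\ref{id}) and using $w^{2}\leq w$, we get the bound for $\int|\nabla f|^{2}$.
\end{proof}

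\subsection{Bounded geometry of the layer}

We use the following estimate of Long and Zhou \cite[Corollary 1.3]{LZ}. It is due to \cite{CFFS} for $n=3$ and to \cite{FRS} for $n=4$, and for $n=5,6$ it relies on \cite{OAI1}. If $n\leq6$, $U$ is a stable classical solution of the one phase problem in $B_{1}(z)$, and $z\in\partial\{U>0\}$, then
\begin{equation}
|D^{2}U|\leq C_{n}\quad\text{in }B_{1/2}(z)\cap\{U>0\}.\label{curv}
\end{equation}
As $u$ is $1$-Lipschitz, this applies to $1+u$ or $1-u$ at each $z\in\Gamma$. Together with interior estimates and \cite{KN}, it shows that all derivatives of $u$ are bounded in $\overline{\Omega}$. The gradient flow of $u$ then provides a collar of $\Gamma$ of uniform width.

Thus $\overline{\Omega}$, with its intrinsic distance, is a manifold with boundary of bounded geometry. We denote its metric balls by $D_{r}(x)$. For any points $x_{j}$, a subsequence of $(\overline{\Omega},x_{j},u)$ converges in the pointed smooth sense. The limit is a complete connected manifold, possibly with boundary, which is isometrically immersed in $\R^{n}$ and carries a solution of (\ref{EN}). If its boundary is nonempty, (\ref{rigid}) applies to it, and a flat limit is a slab of width $2$. The next lemma shows that the boundary is always nonempty.

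\begin{lemma}
\label{thin}The function $\dist(\cdot,\Gamma)$ is bounded in $\Omega$.
\end{lemma}

\begin{proof}
Let $w=(|p|-k\Phi)_{+}$ with $k=10^{-3}$. By the interior gradient estimate, there is $L\geq3$ such that $w=0$ where $\dist(\cdot,\Gamma)\geq L$. Put $g=\min\{1,(\dist(\cdot,\Gamma)-L)_{+}\}$ in $\Omega$ and $g=0$ elsewhere. Suppose $0\in\Omega$ and $d=\dist(0,\Gamma)$ is large. Let $m(R)=|\{g=0\}\cap B_{R}|$.

If $0<g(x)<1$ and $y\in\Gamma$ is nearest to $x$, then $\Omega$ contains a ball of radius $3$ tangent at $y$. A slab of width $2$ contains no such ball, so by compactness $\int_{D_{1}(y)}w|S|^{2}\geq c$. Fubini's theorem and Lemma \ref{tilt} give, for $R\geq d$,
\[
\int_{B_{R}}|\nabla g|\leq C\int_{\Omega\cap B_{R+L+2}}w|S|^{2}\leq CR^{-2}m(2R).
\]
Since $g=1$ in $B_{d/2}$, the Sobolev--Poincar\'{e} inequality yields, for each fixed $l$,
\[
m(R)\leq C_{l}\left(d^{-2}m(2R)\right)^{\frac{n}{n-1}},\qquad d\leq R\leq2^{l}d.
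\]
The iterates of $a\mapsto\frac{n}{n-1}(a-2)$, starting from $a=n$, become negative after a number $l$ of steps depending only on $n$. Starting from $m(2^{l+1}d)\leq Cd^{n}$, we get $m(2d)\to0$ as $d\to\infty$. But $g=0$ on a unit ball centered on $\Gamma\cap\partial B_{d}$. Hence $d$ is bounded.
\end{proof}

\section{A weighted minimal hypersurface inside the layer\label{S3}}

Adding variables preserves stability. So from here to the end of Section \ref{S6} we assume $n=5$.

By (\ref{S}) and (\ref{rigid}), $\Omega$ is unbounded. By (\ref{stab}) and the exhaustion argument of \cite{FS}, there is a function $\Psi>0$ on $\overline{\Omega}$ with
\begin{equation}
\Delta\Psi=0\text{ in }\Omega,\qquad\partial_{\n}\Psi=H_{\Gamma}\Psi\text{ on }\Gamma.\label{Psi}
\end{equation}
By the Harnack inequality, all derivatives of $\log\Psi$ of positive order are bounded. The equation $\Delta u=0$ gives $\Div_{\Gamma}\n=-H_{\Gamma}$, and so
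\begin{equation}
\Div_{\Gamma}\n+\partial_{\n}\log\Psi=0.\label{Gmin}
\end{equation}
In other words, $\Gamma$ is stationary for the weighted area $\int\Psi\,d\mathcal{H}^{4}$.

For a hypersurface $\Sigma\subset\overline{\Omega}$ with unit normal $\nu$, we write $A=D\nu$, $H=\operatorname{tr}A$, and
\[
\kappa:=|A|^{2}+|\nabla_{\R^{5}}\log\Psi|^{2}.
\]
Its intrinsic balls are denoted by $B_{r}^{\Sigma}(x)$.

\begin{proposition}
\label{Sigma}There is a set $E$ with $\{u=1\}\subset E\subset\{u>-1\}$ which locally minimizes $\int_{\partial^{\ast}E}\Psi$ among such sets. Its boundary $\Sigma\subset\overline{\Omega}$ is a smooth properly embedded hypersurface, and it is a graph with uniform estimates in balls $D_{r}(x)$, $x\in\Sigma$, of a fixed radius. Each component $M$ of $\Sigma$ is noncompact and carries a function $v$ with $|\nabla v|\leq C$ and
\begin{equation}
\Delta_{M}v+\frac{3}{4}|\nabla v|^{2}+|A|^{2}\leq0,\qquad\Delta_{M}v\leq-c\left(\kappa+|\nabla v|^{2}\right).\label{v}
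\end{equation}
\end{proposition}

\begin{proof}
Minimize among admissible sets that agree with $\{u=1\}$ outside $B_{R}$, and let $R\to\infty$. This gives $E$. In a boundary chart of $\overline{\Omega}$, extended by the adjacent phase, we have a weighted Plateau problem with a uniformly smooth obstacle. So $E$ is almost minimizing with uniform constants. Since $n\leq7$, $\Sigma$ is uniformly $C^{1,\alpha}$ \cite{Tam}, and it is $W^{2,s}_{loc}$ for all $s<\infty$ because its mean curvature is bounded.

Let $\nu$ be the normal pointing into $E$, and put $\ell=\log\Psi$. The equation $H+\partial_{\nu}\ell=0$ holds in $\Sigma\cap\Omega$ by minimality, and almost everywhere on $\Sigma\cap\Gamma$ by (\ref{Gmin}). Schauder theory gives uniform smooth estimates. By the strong maximum principle, a component $M$ either lies in $\Omega$ or is a component of $\Gamma$.

In both cases we may vary $M$ to one side. Hence the second variation
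\[
\int_{M}\Psi\left[|\nabla\varphi|^{2}-\left(|A|^{2}-D^{2}\ell(\nu,\nu)\right)\varphi^{2}\right]
\]
is nonnegative for $\varphi\geq0$, and therefore for all compactly supported $\varphi$. Put $a=\nabla_{M}\ell$. By (\ref{Psi}), $\Delta\ell=-|a|^{2}-H^{2}$, while $\Delta\ell=\Delta_{M}\ell+H\partial_{\nu}\ell+D^{2}\ell(\nu,\nu)$. Thus
\[
-D^{2}\ell(\nu,\nu)=\Delta_{M}\ell+|a|^{2}.
\]
Consequently there is $\phi>0$ on $M$ with
\[
\Delta_{M}\phi+a\cdot\nabla\phi+\left(|A|^{2}+\Delta_{M}\ell+|a|^{2}\right)\phi\leq0,
\]
and with equality if $M$ is noncompact \cite{FS}. Set $b=\nabla\log\phi$ and $v=\ell+\log\phi$. Since $|a|^{2}+a\cdot b+|b|^{2}=\frac{3}{4}|a+b|^{2}+\frac{1}{4}|a-b|^{2}$, we obtain
\[
\Delta_{M}v+\frac{3}{4}|\nabla v|^{2}+\frac{1}{4}|a-b|^{2}+|A|^{2}\leq0.
\]
This gives (\ref{v}), because $\kappa=|A|^{2}+|a|^{2}+H^{2}$. If $M$ were compact, integration would give $A\equiv0$, which is impossible. So $\phi$ solves an equation with uniformly bounded coefficients, and the Harnack inequality bounds $b$.
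\end{proof}

\medskip

Multiplying (\ref{v}) by $f^{2}$, with $f$ compactly supported, we get
\begin{equation}
\frac{3}{4}\int_{M}|A|^{2}f^{2}\leq\int_{M}|\nabla f|^{2},\qquad\int_{M}\kappa f^{2}\leq C\int_{M}|\nabla f|^{2}.\label{34}
\end{equation}
We apply the Michael--Simon inequality \cite{MS} to $|f|^{3}$ and use (\ref{34}) to control the mean curvature term. This gives the Sobolev inequality, and with it the usual lower bound for the area:
\begin{equation}
\Big(\int_{M}f^{4}\Big)^{1/2}\leq C\int_{M}|\nabla f|^{2},\qquad|B_{r}^{\Sigma}(x)|\geq cr^{4}\text{ for all }r>0.\label{Sob}
\end{equation}

\subsection{Closed one-forms on $\Sigma$}

\begin{lemma}
\label{boch}Let $\alpha$ be a smooth closed one-form on $M$, and let $\beta\in\{1,\frac{9}{8}\}$. For compactly supported $\varphi$,
\[
\int_{M}\left|\nabla(|\alpha|^{\beta}\varphi)\right|^{2}\leq C\int_{M}\left[|\alpha|^{2\beta}|\nabla\varphi|^{2}+|\alpha|^{2\beta-2}(\Div\alpha)^{2}\varphi^{2}\right].
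\]
\end{lemma}

\begin{proof}
In terms of the principal curvatures, the eigenvalues of $\Ric_{M}$ are $\lambda_{i}\sum_{j\neq i}\lambda_{j}$. Hence $\Ric_{M}\geq-\frac{\sqrt{3}}{2}|A|^{2}$. Put $y=|\alpha|$ and $\tau=\Div\alpha$. Since $\nabla\alpha$ is symmetric, $|\nabla\alpha|^{2}\geq(\frac{4}{3}-\epsilon)|\nabla y|^{2}-C_{\epsilon}\tau^{2}$ for each $\epsilon>0$. We multiply Bochner's formula
\[
\tfrac{1}{2}\Delta y^{2}=|\nabla\alpha|^{2}+\alpha\cdot\nabla\tau+\Ric_{M}(\alpha,\alpha)
\]
by $y^{2\beta-2}\varphi^{2}$, and integrate by parts the left side and the term containing $\nabla\tau$. Let $\mathcal{R}$ be the integral on the right side of the statement, and let $\mathcal{I}=\int y^{2\beta-2}|\nabla y|^{2}\varphi^{2}$. By Young's inequality and (\ref{34}),
\[
\Big(2\beta-\frac{2}{3}-\epsilon\Big)\mathcal{I}\leq\frac{\sqrt{3}}{2}\int|A|^{2}y^{2\beta}\varphi^{2}+C_{\epsilon}\mathcal{R}\leq\Big(\frac{2}{\sqrt{3}}\beta^{2}+\epsilon\Big)\mathcal{I}+C_{\epsilon}\mathcal{R}.
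\]
For both values of $\beta$ we have $2\beta-\frac{2}{3}>\frac{2}{\sqrt{3}}\beta^{2}$, and the lemma follows.
\end{proof}

\medskip

The next lemma follows the argument of Cao, Shen and Zhu \cite{CSZ}.

\begin{lemma}
\label{bounds}Every closed connected two-sided hypersurface $N\subset M$ bounds a compact domain in $M$.
\end{lemma}

\begin{proof}
Let $\omega$ be the differential of a function that increases from $0$ to $1$ across a tubular neighbourhood of $N$, extended by zero. By (\ref{Sob}), $\int|\omega-df|^{2}$ has a minimizer $f\in L^{4}(M)$ in the completion of $C_{c}^{\infty}(M)$ under the Dirichlet norm. The form $\alpha=\omega-df$ is closed, coclosed and in $L^{2}$. Lemma \ref{boch} with $\beta=1$ and (\ref{Sob}) give $\alpha=0$. So $f$ is locally constant outside the neighbourhood, and its values on the two sides differ by $1$. Thus $N$ separates $M$. A side on which this constant is nonzero has finite area, and is therefore relatively compact by (\ref{Sob}).
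\end{proof}

\subsection{Comparison of $\Sigma$ with the layer}

Call $x\in\Sigma$ \emph{$\varepsilon$-flat} if $|p-\nu(x)|<\varepsilon$ in $D_{20}(x)$, and $\Sigma\cap D_{20}(x)$ lies in a graph over $\nu(x)^{\perp}$ whose first and second derivatives are smaller than $\varepsilon$.

\begin{lemma}
\label{flat}For each $\varepsilon>0$ there is $\delta>0$ such that $x\in\Sigma$ is $\varepsilon$-flat whenever $\int_{B_{1}^{\Sigma}(x)}\kappa<\delta$.
\end{lemma}

\begin{proof}
Otherwise, take a pointed limit of $\overline{\Omega}$, $u$, $\Psi/\Psi(x_{j})$ and $E$ at points $x_{j}$ which are not $\varepsilon$-flat and at which the integrals tend to zero. The limit of $\Psi$ is harmonic, and its full gradient vanishes on a piece of hypersurface. By unique continuation it is constant. Then (\ref{Psi}) gives $H_{\Gamma}=0$, so the limit is a slab, by Lemma \ref{thin} and (\ref{rigid}).

The limit of $\Sigma$ is minimal, and it minimizes area among hypersurfaces separating the two faces of the slab. Comparison with a parallel hyperplane shows that its area in $B_{R}$ is at most $\omega_{4}R^{4}+CR^{3}$, where $\omega_{4}$ is the volume of the unit ball of $\R^{4}$. By the monotonicity formula it is a single hyperplane, necessarily parallel to the faces. The convergence is smooth and of multiplicity one, so $x_{j}$ is $\varepsilon$-flat for large $j$. This is a contradiction.
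\end{proof}

\medskip

Given a small $\varepsilon$, let $d_{\varepsilon}$ be the distance in $\Sigma$ to the set of points which are not $\varepsilon$-flat. Put
\[
\theta=\min\{1,(d_{\varepsilon}-1)_{+}\},\qquad Y=\{d_{\varepsilon}\leq2\}.
\]
Thus $\theta=1$ outside $Y$, and
\begin{equation}
\int_{B_{4}^{\Sigma}(y)}\kappa\geq\delta\quad\text{for }y\in Y.\label{Y}
\end{equation}

If $d_{\varepsilon}(x)>0$, let $I_{x}$ be the component of $(x+\R\nu(x))\cap\overline{\Omega}$ containing $x$. It is a segment of length $2+O(\varepsilon)$ with endpoints on $\Gamma$. Two such segments could meet only if their base points were on the same nearly flat graph, so they are disjoint. Let $\pi$ be the map sending $I_{x}$ to $x$. The differential of $(x,t)\mapsto x+t\nu(x)$ is within $O(\varepsilon)$ of an isometry, and $\theta\circ\pi$, extended by zero, is Lipschitz on $\overline{\Omega}$. If $P_{x}$ denotes the projection onto $T_{x}\Sigma$, then
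\begin{equation}
T=2P_{x}+O(\varepsilon)\quad\text{on }I_{x}.\label{TP}
\end{equation}

Let $U\subset\Sigma$ be a smooth domain and let $X$ be a Lipschitz vector field on $\R^{5}$, with $U$ bounded or $X$ compactly supported. Put $X^{\ast}(x)=\sup_{B_{3}(x)}|X|$. By (\ref{T}), the divergence theorem for $(\theta\circ\pi)TX$ in $\pi^{-1}(U)$ gives
\begin{equation}
\Big|\int_{\pi^{-1}(U)}(\theta\circ\pi)\,T:DX\Big|\leq C\int_{\partial U}X^{\ast}+C\int_{U\cap Y}X^{\ast}.\label{transfer}
\end{equation}

\section{Area growth of the components of $\Sigma$\label{S4}}

We fix a component $M$ and a point of $\R^{5}$, which we take as the origin, and write $r=|x|$. We need the spectral Bishop--Gromov theorem in dimension three (\cite[Theorem 5.1]{CLMS}, \cite[Theorem 1]{AX}). It says that if a closed connected Riemannian $3$-manifold carries a function $\psi>0$ with
\begin{equation}
\Ric(e,e)-2\frac{\Delta\psi}{\psi}\geq2\lambda>0\quad\text{for all unit vectors }e,\label{BG}
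\end{equation}
then its volume is at most $2\pi^{2}\lambda^{-3/2}$. As in \cite{CLMS}, we apply it to a $\mu$-bubble in the Gulliver--Lawson metric $r^{-2}g$, where $g$ is the induced metric.

\begin{lemma}
\label{bubble}Each compact connected set $K\subset M$ lies in a compact smooth domain $U\subset M$ with
\[
\int_{\partial U}r^{-3}\leq128\pi^{2}.
\]
\end{lemma}

\begin{proof}
Choose $\rho$ such that $K\subset B_{\rho}$ and such that $\rho$ and $e^{8\pi}\rho$ are regular values of $r|_{M}$. For $\rho<r<e^{8\pi}\rho$ define
\[
W=\frac{9}{10}v-\log r,\qquad h=\frac{1}{r}\cot\Big(\frac{1}{8}\log\frac{r}{\rho}\Big).
\]
This part of $M$ is relatively compact, and $h\to+\infty$ and $h\to-\infty$ at its inner and outer boundary respectively. So the functional
\[
\int_{\partial U_{0}}e^{W}-\int(\chi_{U_{0}}-\chi_{U_{\ast}})he^{W},
\]
where $U_{\ast}$ is a fixed reference domain, has a smooth minimizer $U_{0}$ with $M\cap\overline{B_{\rho}}\subset U_{0}\Subset B_{e^{8\pi}\rho}$, see \cite{CL}.

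By Lemma \ref{bounds}, each component $N_{i}$ of $\partial U_{0}$ bounds a compact domain $U_{i}$. Since $M$ is connected and noncompact, $\chi_{U_{0}}=\sum\chi_{U_{i}}$ modulo $2$. Hence some $U_{i}$ meets $K$, and then it contains $K$. It remains to estimate $N=N_{i}$.

Let $\eta$ be the normal of $N$ in $M$ pointing out of $U_{0}$. Let $B=\nabla\eta$ be the second fundamental form and $H_{N}$ its trace. The first variation gives $H_{N}+\partial_{\eta}W=h$. The second variation gives a function $\phi>0$ on $N$ with
\[
\Delta_{N}\phi+\nabla_{N}W\cdot\nabla\phi+\left(|B|^{2}+\Ric_{M}(\eta,\eta)-\nabla_{M}^{2}W(\eta,\eta)+\partial_{\eta}h\right)\phi\leq0.
\]
Put $s=W+\log\phi$. Using $\Delta_{M}W=\Delta_{N}W+H_{N}\partial_{\eta}W+\nabla_{M}^{2}W(\eta,\eta)$, we rewrite this as
\begin{equation}
-\Delta_{N}s\geq\nabla s\cdot(\nabla s-\nabla_{N}W)+|B|^{2}+\Ric_{M}(\eta,\eta)-\Delta_{M}W+H_{N}\partial_{\eta}W+\partial_{\eta}h.\label{b1}
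\end{equation}

We shall verify (\ref{BG}) for $(N,r^{-2}g)$ with $\psi=(re^{s})^{1/2}$. All the formulas are homogeneous under dilation, so we may compute at a point where $r=1$. Write
\[
x=\xi+y\eta+z\nu,\qquad\frac{9}{10}\nabla_{M}v=Z+Z_{1}\eta,\qquad\xi,Z\in TN.
\]
Then $|\xi|^{2}+y^{2}+z^{2}=1$, $\nabla_{N}W=Z-\xi$ and $\partial_{\eta}W=Z_{1}-y$. Let $e_{1}=\eta$, $e_{2}=e$, $e_{3}$, $e_{4}$ be an orthonormal basis of $TM$. We have
\[
\nabla_{N}^{2}\log r\,(e,e)=1-2(\xi\cdot e)^{2}-B_{22}y-A_{22}z,\qquad\Delta_{M}\log r=2+2z^{2}-Hz.
\]
By the formulas for a conformal change in dimension three, the left side of (\ref{BG}) equals
\begin{equation}
\mathcal{F}=\Ric_{N}(e,e)+1-(\xi\cdot e)^{2}-B_{22}y-A_{22}z-\frac{1}{2}|\xi|^{2}-\Delta_{N}s-\frac{1}{2}|\nabla s|^{2}.\label{b2}
\end{equation}
By (\ref{v}),
\[
-\Delta_{M}W\geq\frac{9}{10}|A|^{2}+\frac{5}{6}\left(|Z|^{2}+Z_{1}^{2}\right)+2+2z^{2}-Hz.
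\]
We insert this and (\ref{b1}) in (\ref{b2}), use the Gauss equations, and write the constant $3$ as $3(|\xi|^{2}+y^{2}+z^{2})$. The result is $\mathcal{F}\geq G_{1}+G_{2}+G_{3}$, where
\begin{align*}
G_{1}&=\frac{1}{2}|\nabla s|^{2}-\nabla s\cdot(Z-\xi)+\frac{5}{6}|Z|^{2}+\frac{3}{2}|\xi|^{2},\\
G_{2}&=\sum_{j=3,4}(B_{22}B_{jj}-B_{2j}^{2})+|B|^{2}-B_{22}y+H_{N}(Z_{1}-y)+\frac{5}{6}Z_{1}^{2}+3y^{2}+\partial_{\eta}h,\\
G_{3}&=\sum_{i=1,2}\sum_{j>i}(A_{ii}A_{jj}-A_{ij}^{2})+\frac{9}{10}|A|^{2}-(A_{22}+H)z+5z^{2}.
\end{align*}

The inequality
\begin{equation}
\frac{5}{6}|Z|^{2}-\frac{1}{2}|Z-\xi|^{2}\geq-\frac{5}{4}|\xi|^{2}\label{b3}
\end{equation}
holds for all vectors, and gives $G_{1}\geq\frac{1}{4}|\xi|^{2}$.

In $G_{2}$, the first two terms add up to at least $\frac{1}{2}(H_{N}^{2}+B_{22}^{2})$. Moreover,
\[
\frac{1}{2}B_{22}^{2}-B_{22}y\geq-\frac{1}{2}y^{2},\qquad\frac{1}{2}H_{N}^{2}+H_{N}(Z_{1}-y)=\frac{1}{2}h^{2}-\frac{1}{2}(Z_{1}-y)^{2},
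\]
and $\partial_{\eta}h\geq-hy-\frac{1}{8}(1+h^{2})$. Applying (\ref{b3}) to $Z_{1}$ and $y$, we find
\[
G_{2}\geq\frac{1}{2}h^{2}-hy+\frac{5}{4}y^{2}-\frac{1}{8}(1+h^{2})\geq\frac{1}{4}y^{2}-\frac{1}{8}.
\]

In $G_{3}$, the off-diagonal entries contribute nonnegative terms. With $t=A_{11}+A_{22}$, $d=A_{11}-A_{22}$ and $m=A_{33}+A_{44}$,
\begin{align*}
G_{3}&\geq\frac{7}{10}t^{2}+tm+\frac{9}{20}m^{2}+\frac{1}{5}d^{2}-\Big(\frac{3}{2}t+m-\frac{1}{2}d\Big)z+5z^{2}\\
&=\frac{9}{20}\Big(m+\frac{10}{9}(t-z)\Big)^{2}+\Big(\frac{13}{90}t^{2}-\frac{7}{18}tz\Big)+\Big(\frac{1}{5}d^{2}+\frac{1}{2}dz\Big)+\frac{40}{9}z^{2}\geq3z^{2}.
\end{align*}
Altogether $\mathcal{F}\geq\frac{1}{4}-\frac{1}{8}$. So (\ref{BG}) holds with $\lambda=\frac{1}{16}$, which proves the lemma.
\end{proof}

\medskip

The monotonicity formula on $M$ has an error term involving $H$. We avoid it by using the monotonicity formula of the layer instead.

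\begin{proposition}
\label{area}For every component $M$ of $\Sigma$, every $x\in\R^{5}$ and every $R\geq1$,
\[
|M\cap B_{R}(x)|\leq CR^{4},\qquad\int_{M\cap B_{R}(x)}\kappa\leq CR^{2}.
\]
\end{proposition}

\begin{proof}
Take $x=0$ and fix a small $\varepsilon$. Let $U$ be given by Lemma \ref{bubble}. For $R\geq10$ put
\[
\varrho=\max\{R,r\}^{-3},\qquad X=\max\{R,r\}^{-4}\,x.
\]
Then $X^{\ast}\leq C\varrho$ and $\int_{\partial U}\varrho\leq C$. In $B_{R}$ we have $T:DX\geq5R^{-4}$. Outside $B_{R}$,
\[
T:DX=r^{-4}\left(q+8(p\cdot x/r)^{2}\right)\geq0.
\]
Hence (\ref{transfer}) gives
\begin{equation}
R^{-4}|U\cap B_{R/2}|\leq C+C\int_{U\cap Y}\varrho.\label{a1}
\end{equation}

Let $y\in Y$ and $\mathcal{B}=B_{4}^{\Sigma}(y)$. If $|\mathcal{B}\setminus U|\leq\delta/(2\sup\kappa)$, then $\int_{U\cap\mathcal{B}}\kappa\geq\delta/2$ by (\ref{Y}). Otherwise the relative isoperimetric inequality gives $|U\cap\mathcal{B}|\leq C|\partial U\cap\mathcal{B}|$. In both cases
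\[
|U\cap\mathcal{B}|\leq C\int_{U\cap\mathcal{B}}\kappa+C|\partial U\cap\mathcal{B}|.
\]
Summing over a maximal $1$-separated subset of $Y$, we get $\int_{U\cap Y}\varrho\leq C+C\int_{U}\kappa\varrho$. Next we multiply the second inequality of (\ref{v}) by $\varrho$ and integrate over $U$. Since $|\nabla v|\leq C$,
\[
\int_{U}\kappa\varrho\leq C\int_{\partial U}\varrho+C\int_{U}\frac{|\nabla\varrho|^{2}}{\varrho}\leq C+C\int_{U\setminus B_{R}}r^{-5}.
\]

For $R_{0}\geq10$ let $\Theta=\sup_{t\geq R_{0}/2}t^{-4}|U\cap B_{t}|$, which is finite because $U$ is compact. For $R\geq R_{0}$ the last integral is at most $C\Theta/R_{0}$. So (\ref{a1}) yields $\Theta\leq C+C\Theta/R_{0}$. Fixing $R_{0}$ large, we get $\Theta\leq C$, independently of $K$. Letting $K$ exhaust $M$ proves the first estimate. The second one follows from it and (\ref{34}).
\end{proof}

\section{Asymptotic analysis of $\Sigma$\label{S5}}

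A \emph{blow-down sequence} is a sequence $M_{j}=R_{j}^{-1}(M^{j}-x_{j})$, where $R_{j}\to\infty$, $x_{j}\in\R^{5}$ and the $M^{j}$ are components of $\Sigma$. Let $\mathcal{V}$ be the set of varifold limits of such sequences. By a diagonal argument, $\mathcal{V}$ is closed under translations, dilations and limits. For the theory of varifolds we refer to \cite{Simon}.

The first inequality of (\ref{34}), the estimates (\ref{Sob}) and Lemma \ref{boch} are scale invariant, so they hold on $M_{j}$. By Proposition \ref{area},
\begin{equation}
|M_{j}\cap B_{r}(x)|\leq Cr^{4},\qquad\int_{M_{j}\cap B_{r}(x)}|A|^{2}\leq Cr^{2}\qquad\text{for }r\geq R_{j}^{-1}.\label{sc}
\end{equation}
A \emph{piece} of $M_{j}$ in an open ball $B$ is a component of $M_{j}\cap B$. By (\ref{Sob}) and (\ref{sc}), the number of pieces meeting the concentric ball of half the radius is bounded.

\begin{lemma}
\label{stat}Every $V\in\mathcal{V}$ is a stationary integral varifold, and so is every limit in $B$ of pieces of a blow-down sequence. On the regular part of $V$, the inequality $\frac{3}{4}\int|A|^{2}f^{2}\leq\int|\nabla f|^{2}$ holds for compactly supported $f$.
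\end{lemma}

\begin{proof}
By (\ref{sc}) the first variations are locally bounded, so the limits are integral by Allard's compactness theorem. Let $X\in C_{c}^{\infty}(B;\R^{5})$, and let $U\subset M^{j}$ correspond to a piece, or to all of $M_{j}\cap B$. We use (\ref{transfer}) with the field $X_{j}=X((\cdot-x_{j})/R_{j})$. There is no contribution from $\partial U$. By (\ref{Y}) and Proposition \ref{area}, $|U\cap Y|\leq C_{\varepsilon}R_{j}^{2}$. Integrating (\ref{TP}) over the segments $I_{x}$, we find
\[
\Big|\int_{U}\Div_{\Sigma}X_{j}\Big|\leq C\varepsilon R_{j}^{3}+C_{\varepsilon}R_{j}^{2}.
\]
Divide by $R_{j}^{3}$, let $j\to\infty$, and then let $\varepsilon\to0$. This proves stationarity.

For the last assertion, apply (\ref{34}) to an ambient extension of $f$. The right side converges by varifold convergence, and the left side is lower semicontinuous by \cite{Hut}. The multiplicity is constant on each component of the regular part, so it can be divided out.
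\end{proof}

\medskip

The next lemma shows that sheets which are close to each other at large scales are not joined in $\Sigma$.

\begin{lemma}
\label{mult}Suppose $M_{j}\to V$, and the tangent planes of $V$ belong almost everywhere to a finite set. Then any sequence of pieces of $M_{j}$ in a ball $B$ has a subsequence converging in $B$ either to zero or to a hyperplane with multiplicity one. Two hyperplanes obtained in this way, from such blow-down sequences with the same $x_{j}$ and $R_{j}$, coincide or are disjoint in $B$.
\end{lemma}

\begin{proof}
Let $\mathcal{N}_{0}$ be the finite set of unit normals, with both signs, of these planes. Choose a smooth map $\Lambda:S^{4}\to\R^{5}$ which equals $\nu_{0}$ near each $\nu_{0}\in\mathcal{N}_{0}$, and put $f_{j}=\Lambda(\nu)$ on $M_{j}$. By varifold convergence, $\dist(\nu,\mathcal{N}_{0})\to0$ locally in measure. Therefore the measure of $\{\nabla f_{j}\neq0\}$ in each ball tends to zero. By (\ref{sc}), $\nabla f_{j}$ is uniformly bounded in $L^{2}$ on unit balls.

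Let $g_{j}$ be a solution of $g_{j}-\Delta g_{j}=f_{j}$ on $M_{j}$, obtained by exhaustion with zero boundary values. Then $g_{j}$ and $\Delta g_{j}$ are uniformly bounded, so $\nabla g_{j}$ is uniformly bounded in $L^{2}$ on unit balls. We apply Lemma \ref{boch} and (\ref{Sob}) to the differentials of the components of $g_{j}$, first with $\beta=1$ and then with $\beta=\frac{9}{8}$. This gives
\begin{equation}
\int_{M_{j}\cap B_{1}(x)}|\nabla g_{j}|^{9/2}\leq C\quad\text{for all }x\in\R^{5}.\label{92}
\end{equation}
Testing the equation with $e^{-|x|/2}(g_{j}-f_{j})$, we get
\[
\frac{3}{4}\int_{M_{j}}e^{-|x|/2}\left(|g_{j}-f_{j}|^{2}+|\nabla g_{j}|^{2}\right)\leq\int_{M_{j}}e^{-|x|/2}|\nabla g_{j}||\nabla f_{j}|.
\]
The right side tends to zero by H\"{o}lder's inequality, (\ref{92}) and the smallness of $\{\nabla f_{j}\neq0\}$. Hence $g_{j}-\nu$ and $\dist(g_{j},\mathcal{N}_{0})$ tend to zero locally in measure.

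By Stampacchia's iteration, (\ref{Sob}) implies
\[
\sup|f|\leq C\|\nabla f\|_{L^{9/2}}\,|\{f\neq0\}|^{1/36}
\]
for compactly supported $f$. We apply this to $(\varphi\dist(g_{j},\mathcal{N}_{0})-\epsilon)_{+}$, where $\varphi$ is a cutoff function and $\epsilon>0$. It follows that $\dist(g_{j},\mathcal{N}_{0})\to0$ locally \emph{uniformly}.

Now let $M_{j}'$ be a piece in $B$. It is connected, so along a subsequence $g_{j}$ is uniformly close on $M_{j}'$ to a single $\nu_{0}\in\mathcal{N}_{0}$. Thus $\nu\to\nu_{0}$ in measure on $M_{j}'$. The piece divides $B$ into two components, and $\nu$ points into one of them, say $E_{j}$. Along a further subsequence, $E_{j}\to E_{\infty}$ in $L^{1}$ and $\mathcal{H}^{4}|_{M_{j}'}\to\mu$, with $D\chi_{E_{\infty}}=\nu_{0}\,\mu$ in $B$. Hence $\chi_{E_{\infty}}$ is a nondecreasing function of $x\cdot\nu_{0}$. So $\mu$ is zero or the area measure of one hyperplane.

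Finally, two pieces as in the last assertion are equal or disjoint. If they are disjoint, then one side of the first does not meet one side of the second. This property passes to the limit in $L^{1}$, and it fails for hyperplanes which cross in $B$.
\end{proof}

\begin{proposition}
\label{planes}Every nonzero $V\in\mathcal{V}$ is a finite sum of parallel hyperplanes.
\end{proposition}

\begin{proof}
\emph{Step 1. A nonzero cone in $\mathcal{V}$ with finitely many tangent planes is a multiple of a hyperplane.} By Lemma \ref{mult}, in $B_{1/2}$ it is a finite sum of hyperplanes which do not cross. They all contain the origin, so they coincide. This applies in particular to a cone which is invariant under translations along a three dimensional subspace, since it consists of finitely many half-hyperplanes.

\smallskip

\emph{Step 2. Regularity at flat points.} Let $V=\lim M_{j}$, and suppose that $\rho_{l}^{-1}(V-x)$ converges to a multiple of a hyperplane, where $\rho_{l}\to0$ or $\rho_{l}\to\infty$. Let $\epsilon_{0}$ be the constant of Allard's regularity theorem. We claim that if $l$ is large, and then $j$ is large, every piece $M'$ of $M_{j}$ in $B_{\rho_{l}}(x)$ satisfies
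\[
|M'\cap B_{\rho_{l}/2}(y)|\leq(1+\epsilon_{0})\,\omega_{4}(\rho_{l}/2)^{4}\quad\text{for all }y\in B_{\rho_{l}/4}(x).
\]
Otherwise a diagonal sequence $\rho_{l}^{-1}(M_{j(l)}-x)$ would contradict Lemma \ref{mult}.

Fix such an $l$ and pass to the limit in the finitely many pieces meeting $B_{\rho_{l}/2}(x)$. By Lemma \ref{stat} and Allard's theorem, in $B_{\rho_{l}/4}(x)$ the varifold $V$ is a finite sum of smooth embedded minimal hypersurfaces, with
\begin{equation}
|A|\leq C/\rho_{l}.\label{Al}
\end{equation}
Where several of them meet, the tangent cone of $V$ is a finite sum of hyperplanes, so by Step 1 they are tangent. By Hopf's lemma, two minimal graphs which meet only tangentially are disjoint or coincide. Hence $\spt V$ is a smooth embedded hypersurface in $B_{\rho_{l}/4}(x)$.

\smallskip

\emph{Step 3. Every nonzero cone in $\mathcal{V}$ is a multiple of a hyperplane.} Otherwise choose a counterexample $V=\mathbf{C}\times\R^{4-k}$ with $k$ minimal. By Step 1, $2\leq k\leq4$. At points outside $\{0\}\times\R^{4-k}$, tangent cones have one more invariant direction, so they are flat. By Step 2, the link $L$ of $\mathbf{C}$ is a smooth closed embedded minimal hypersurface of $S^{k}$.

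By Lemma \ref{stat} and separation of variables, the first eigenvalue of $-\Delta_{L}-\frac{3}{4}|A_{L}|^{2}$ is at least $-(k-2)^{2}/4$. On the other hand, Simons' identity and the refined Kato inequality give, as in \cite{TZ},
\[
\Big(\Delta_{L}+\frac{3}{4}|A_{L}|^{2}\Big)|A_{L}|^{3/4}\geq\frac{3}{4}(k-1)|A_{L}|^{3/4}
\]
in the weak sense. Here we used $\frac{3}{4}\geq1-\frac{2}{k-1}$. Since $\frac{3}{4}(k-1)>(k-2)^{2}/4$, we conclude that $A_{L}\equiv0$. Any two equators of $S^{k}$ intersect, so $L$ is a single equator. This is a contradiction.

\smallskip

\emph{Step 4.} Let $V\in\mathcal{V}$ be nonzero. By Step 3, its tangent cones at infinity are multiples of hyperplanes. So Step 2 applies with $\rho_{l}\to\infty$, and (\ref{Al}) shows that $\spt V$ is smooth, embedded and totally geodesic. It is therefore a union of disjoint hyperplanes, and there are finitely many by (\ref{sc}).
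\end{proof}

\section{The proof of Theorem \ref{main}\label{S6}}

We first show that a function on $\Omega$ with small Rayleigh quotient must spread over a large part of a \emph{single} component of $\Sigma$. The number of components plays no role.

\begin{lemma}
\label{spread}For each $C_{0}$ there are $c_{0},R_{0}>0$ with the following property. Let $R\geq R_{0}$, and let $f\not\equiv0$ be Lipschitz and compactly supported in $\overline{\Omega}$, with
\[
\int_{\Omega}|\nabla f|^{2}\leq C_{0}R^{-2}\int_{\Omega}f^{2}.
\]
Then some component $M$ of $\Sigma$ satisfies
\[
\left|\{x\in M:f\not\equiv0\text{ in }D_{4}(x)\}\right|\geq c_{0}R^{4}.
\]
\end{lemma}

\begin{proof}
Let $\{y_{i}\}$ be a maximal $1$-separated subset of $\overline{\Omega}$. Let $f_{i}$ be the mean of $f$ on $D_{2}(y_{i})$, and let $\{\chi_{i}\}$ be a uniformly Lipschitz partition of unity subordinate to these balls. Put $\bar{f}=\sum f_{i}\chi_{i}$. Then $\bar{f}(x)=0$ if $f\equiv0$ in $D_{4}(x)$. The local Poincar\'{e} inequality and the bounded geometry of $\overline{\Omega}$ and $\Sigma$ give
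\begin{equation}
\int_{\Sigma}|\nabla\bar{f}|^{2}\leq C\int_{\Omega}|\nabla f|^{2}.\label{p1}
\end{equation}

If $\int_{D_{1}(y_{i})}|S|^{2}$ is small, then by Lemma \ref{thin} and compactness, $D_{3}(y_{i})$ contains a segment joining $\{u=-1\}$ to $\{u=1\}$. Such a segment meets $\Sigma$. Hence for each $i$, either $D_{3}(y_{i})$ meets $\Sigma$, or $\int_{D_{1}(y_{i})}|S|^{2}\geq c$. In both cases the Poincar\'{e} inequality yields
\[
\int_{D_{2}(y_{i})}f^{2}\leq C\int_{\Sigma\cap D_{4}(y_{i})}\bar{f}^{2}+C\int_{D_{C}(y_{i})}\left(|\nabla f|^{2}+|S|^{2}f^{2}\right).
\]
Summing over $i$ and using (\ref{S}), we get
\begin{equation}
\int_{\Omega}f^{2}\leq C\int_{\Sigma}\bar{f}^{2}+C\int_{\Omega}|\nabla f|^{2}.\label{p2}
\end{equation}

If $|M\cap\{\bar{f}\neq0\}|\leq c_{0}R^{4}$ for all $M$, then (\ref{Sob}) gives $\int_{M}\bar{f}^{2}\leq Cc_{0}^{1/2}R^{2}\int_{M}|\nabla\bar{f}|^{2}$. We sum over $M$ and use (\ref{p1}) and (\ref{p2}) to obtain
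\[
\int_{\Omega}f^{2}\leq CC_{0}\left(c_{0}^{1/2}+R^{-2}\right)\int_{\Omega}f^{2}.
\]
This is impossible when $c_{0}$ is small and $R$ is large.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $u$ is not flat. Then $q(x_{\ast})>0$ at some $x_{\ast}\in\Omega$. Fix $k<\min\{10^{-3},q(x_{\ast})/10\}$. The functions $w_{e}=(F_{e}-k\Phi)_{+}$ are then positive at $x_{\ast}$ for \emph{every} unit vector $e$. Let $\mathcal{N}$ be a finite $(k/100)$-net in $S^{4}$.

The product $\prod_{e\in\mathcal{N}}\int_{\Omega\cap B_{R}}w_{e}^{2}$ is positive for large $R$, and grows at most polynomially. Each factor is nondecreasing in $R$. Hence there are $R_{j}\to\infty$ such that
\[
\int_{\Omega\cap B_{2R_{j}}}w_{e}^{2}\leq C\int_{\Omega\cap B_{R_{j}}}w_{e}^{2}\quad\text{for all }e\in\mathcal{N}.
\]
Let $\varphi_{j}$ be a standard cutoff function, equal to $1$ in $B_{R_{j}}$ and supported in $B_{2R_{j}}$. By Lemma \ref{tilt}, $f=w_{e}\varphi_{j}$ satisfies the hypothesis of Lemma \ref{spread}. So for each $e\in\mathcal{N}$ there are components $M^{j,e}$ of $\Sigma$ with
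\begin{equation}
\left|\{x\in M^{j,e}\cap B_{3R_{j}}:w_{e}\not\equiv0\text{ in }D_{4}(x)\}\right|\geq c_{0}R_{j}^{4}.\label{big}
\end{equation}

Along a subsequence, $R_{j}^{-1}M^{j,e}$ converges to a nonzero $V^{e}\in\mathcal{V}$ for each $e\in\mathcal{N}$. By Proposition \ref{planes}, $V^{e}$ is a finite sum of parallel hyperplanes. By the last assertion of Lemma \ref{mult}, applied in arbitrarily large balls, hyperplanes belonging to different $e$ do not cross. So all of them have a common unit normal $\nu_{0}$.

Choose $e\in\mathcal{N}$ with $|e-\nu_{0}|\leq k/100$, and fix a small $\varepsilon\leq k/100$. If $x\in\Sigma$ is $\varepsilon$-flat and $\nu(x)$ is within $\varepsilon$ of $\pm\nu_{0}$, then in $D_{4}(x)$ the vector $p$ is within $3k/100$ of $\pm e$. There we have $F_{e}<k/2\leq k\Phi$, and so $w_{e}=0$.

In $M^{j,e}\cap B_{3R_{j}}$, the points which are not $\varepsilon$-flat have measure $O(R_{j}^{2})$, by (\ref{Y}) and Proposition \ref{area}. The points where $\nu$ is not within $\varepsilon$ of $\pm\nu_{0}$ have measure $o(R_{j}^{4})$, by varifold convergence. This contradicts (\ref{big}).
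\end{proof}

\section{The proof of Theorem \ref{mono}\label{S7}}

The function $\partial_{x_{n}}u$ solves (\ref{Psi}), and by Hopf's lemma it is positive in $\overline{\Omega}$. Hence $u$ is stable, and by Theorem \ref{main} we may assume $n=6$. As in Section \ref{S2}, we may also assume that $\Omega$ is connected and $\Gamma\neq\varnothing$. We follow the reduction of \cite{AAC,JM}. Put
\[
u_{t}=u(\cdot+te_{6}),\qquad u^{\pm}=\lim_{t\to\pm\infty}u_{t}.
\]

\begin{lemma}
\label{limits}Each of $u^{\pm}$ is either a constant $\pm1$ or of the form $\mathcal{H}(x\cdot e+c)$ with $|e|=1$. Moreover, $J_{1}(u_{t};B)\to J_{1}(u^{\pm};B)$ as $t\to\pm\infty$, for every ball $B$.
\end{lemma}

\begin{proof}
By the compactness of Section \ref{S2}, each component of $\{|u^{\pm}|<1\}$ is the embedded interior of a pointed limit of $\overline{\Omega}$. This limit has nonempty boundary, by Lemma \ref{thin}. If two of its boundary points had the same image, two sheets with $H_{\Gamma}\geq0$ would touch from outside. The maximum principle would give $H_{\Gamma}=0$ there, and (\ref{rigid}) would make the limit a slab, which is absurd.

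So each component defines a stable classical solution independent of $x_{6}$. By Theorem \ref{main}, it is a slab on which $u^{\pm}$ is affine. The same compactness gives the almost everywhere convergence of $\nabla u_{t}$ and of $\chi_{(-1,1)}(u_{t})$, and hence the convergence of the energies.

Suppose $u^{+}$ has two slabs. The projection of $\Omega$ along $e_{6}$ is connected. It contains the projections of both slabs and avoids that of $\{u^{+}=-1\}$. Hence the faces on which $u^{+}=-1$ are the two outer ones, and $\Omega$ lies between them. The same reasoning applies to $u^{-}$. It remains to exclude that $|x\cdot e|\leq C$ in $\Omega$ for a unit vector $e\perp e_{6}$.

In that case, we use (\ref{T}) with the vector field $(x\cdot e)f^{2}e$. Since $|Te|^{2}\leq2\,Te\cdot e$ and $Te\cdot e=q+2|p'|^{2}\geq F_{e}^{2}$, we get
\[
\int_{\Omega}F_{e}^{2}f^{2}\leq C\int_{\Omega}|\nabla f|^{2}.
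\]
Take $f=w\varphi$ with $w=(F_{e}-k\Phi)_{+}$. Lemma \ref{tilt} gives $k^{2}\int w^{2}\varphi^{2}\leq C\int w^{2}|\nabla\varphi|^{2}$. By approximation we may take $\varphi=\exp(-|x|/L)$, and for large $L$ this forces $w\equiv0$. Since $k$ is arbitrarily small, $p=\pm e$ in $\Omega$. This contradicts $\partial_{x_{6}}u>0$.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{mono}]
The graphs of the functions $u_{t}$ over $\{|u_{t}|<1\}$ foliate the region $\{(x,s):u^{-}(x)<s<u^{+}(x)\}$. Define $P$ there by $P(x,u_{t}(x))=\nabla u_{t}(x)$. As in \cite{AAC}, the field $\xi=(2P,|P|^{2}-1)$ is divergence free. By the free boundary condition, its last component vanishes at $s=\pm1$. For any function $v$,
\[
|\nabla v|^{2}+1\geq\xi(x,v)\cdot(\nabla v,-1)
\]
wherever the graph of $v$ lies in this region, with equality for $v=u$. The divergence theorem then shows that $J_{1}(u;B)\leq J_{1}(v;B)$ whenever $v=u$ outside a ball $B$ and $u_{-t}\leq v\leq u_{t}$ for some $t$. The same calibration shows that $\mathcal{H}(x\cdot e+c)$ minimizes $J_{1}$ under all compactly supported perturbations. By Lemma \ref{limits}, so do $u^{+}$ and $u^{-}$.

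Now let $v$ be any competitor with $|v|\leq1$ and $v=u$ outside $B$. We compare $u$ with $\max\{u_{-t},\min\{v,u_{t}\}\}$. With all energies taken in $B$, this gives
\[
J_{1}(u)\leq J_{1}(v)+\left[J_{1}(u_{t})-J_{1}(\max\{v,u_{t}\})\right]+\left[J_{1}(u_{-t})-J_{1}(\min\{v,u_{-t}\})\right].
\]
By Lemma \ref{limits}, lower semicontinuity and the minimality of $u^{\pm}$, both brackets have nonpositive upper limits as $t\to\infty$. Thus $u$ is an entire minimizer of $J_{1}$ in $\R^{6}$. Such minimizers are one dimensional for $n\leq7$ \cite{Savin,Val}, and the proof is complete.
\end{proof}

\end{document}
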